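\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{lemmaA}{Lemma A.1}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bp}{\mathbf p}
\newcommand{\Err}{\mathfrak E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Stability of the skyrmion without symmetry]{Global regularity and asymptotic stability of the skyrmion without symmetry assumptions}
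\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the full Skyrme system on $\R^{3+1}$, with no symmetry imposed. We prove that every sufficiently small, regular, and localized perturbation of the degree-one skyrmion launches a global solution, which resolves into a moving skyrmion and a free wave.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main result}

The \textit{Skyrme model} \cite{S1} describes pions and nucleons by a single map $U=(U^0,\vec U):\R^{3+1}\to\mathbb S^3\subset\R\times\R^3$. This map is a critical point of $\int\mathcal L(\p U)\,dt\,dx$, where
\[
\mathcal L(p)=\frac12\,p_\mu\cdot p^\mu+\frac14\Big((p_\mu\cdot p^\mu)^2-(p_\mu\cdot p_\nu)(p^\mu\cdot p^\nu)\Big),
\]
$\p=(\p_t,\nabla)$, and indices are raised with $\mathbf m=\mathrm{diag}(-1,1,1,1)$. Setting $A^\mu=\p\mathcal L/\p p_\mu$ and $\Lambda(p)=A^\mu(p)\cdot p_\mu$, the Euler-Lagrange equations form the quasilinear system
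\begin{equation}\label{main}
\cE(U):=\p_\mu\big(A^\mu(\p U)\big)+\Lambda(\p U)\,U=0.
\end{equation}
Its solutions conserve the momentum $\int A^0(\p U)\cdot\nabla U\,dx$ and the energy
\[
E[U]=\frac12\int_{\R^3}\Big\{|\p U|^2+\sum_{0\le\mu<\nu\le3}|\p_\mu U\wedge\p_\nu U|^2\Big\}dx.
\]
The nucleon is modeled by the \textit{skyrmion}, the static solution of degree one given by
\[
Q(x)=\Big(\cos f(r),\ \frac xr\,\sin f(r)\Big),\qquad r=|x|,
\]
where $f(0)=\pi$, $f(\infty)=0$, and
\begin{equation}\label{ode}
(r^2+2\sin^2f)f''+2rf'+\sin 2f\,\Big(f'^2-1-\frac{\sin^2f}{r^2}\Big)=0.
\end{equation}
Further solutions are obtained from $Q$ by translations, by rotations $R\in SO(3)$ of the last three components, and by Lorentz boosts. We write $Q_v(x-vt)$ for the boost of $Q$ with velocity $v$, and we put
\[
\dist(t)=\inf_{\xi\in\R^3,\,R\in SO(3)}\big\|\nabla\big(U(t)-RQ(\cdot-\xi)\big)\big\|_{L^2}+\|U_t(t)\|_{L^2}.
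\]

If $Q$ is to represent a particle, it should survive a small disturbance of arbitrary shape, radiate the excess energy, and move on. Our main result says that it does.

\begin{theorem}\label{main-th}
There exist $\e_0,C>0$ with the following property. Let $|U_0|=1$, $U_0\cdot U_1=0$, and
\[
\|\jb x^3(U_0-Q)\|_{H^{102}(\R^3)}+\|\jb x^3U_1\|_{H^{101}(\R^3)}\le\e\le\e_0.
\]
\begin{enumerate}
\item[(i)] The system \eqref{main} has a unique global solution with $(U(0),U_t(0))=(U_0,U_1)$ and $U-Q\in C(\R,H^{102})\cap C^1(\R,H^{101})$. For all $t$, it satisfies
\[
\dist(t)\le C\e,\qquad\|\p U(t)\|_{H^{100}}\le C.
\]
\item[(ii)] There exist a velocity $v_+$, smooth curves $\xi_+:[0,\infty)\to\R^3$ and $R_+:[0,\infty)\to SO(3)$, and a finite energy solution $\pi_+:\R^{3+1}\to\R^3$ of the free wave equation, such that $\cQ(t,x):=R_+(t)\,Q_{v_+}(x-\xi_+(t))$ satisfies
\[
\lim_{t\to\infty}\Big(\|(U-\cQ)(t)\|_{L^\infty}+\|\p(U-\cQ)(t)-(0,\p\pi_+(t))\|_{L^2}\Big)=0.
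\]
Moreover,
\[
\lim_{t\to\infty}\xi_+'(t)=v_+,\qquad\lim_{t\to\infty}R_+'(t)=0,\qquad\int_0^\infty|R_+'(t)|^4\,dt<\infty.
\]
\end{enumerate}
The analogue of \textup{(ii)} holds as $t\to-\infty$.
\end{theorem}

\begin{remark}
The theorem says that the angular velocity tends to zero. It does not say that the orientation $R_+(t)$ converges, and this should not be expected. A spinning skyrmion is a rotating dipole and it radiates \cite{Sch}. A formal energy balance gives $\frac d{dt}|R'|^2\sim-|R'|^4$, hence $|R'|\sim t^{-1/2}$. We neither prove nor use this rate. We have also made no attempt to lower the number of derivatives.
\end{remark}

\subsection{Earlier work and comparison to the main result}

The rigorous long time theory of skyrmions has been developed under the equivariant ansatz, which turns \eqref{main} into one scalar equation in $(t,r)$. Static solutions were constructed by Kapitanski\u\i{} and Ladyzhenskaya \cite{KL} and by McLeod and Troy \cite{MT}. Geba, Nakanishi, and Rajeev \cite{GNR} proved scattering for small data. Global regularity for large data is due to Li \cite{Li} and, at lower regularity, to Geba and Grillakis \cite{GG}, whose paper is our starting point. Relaxation to $Q$ was observed numerically by Bizo\'n, Chmaj, and Rostworowski \cite{BCR}, and Creek, Donninger, Schlag, and Snelson \cite{CDSS} proved linear stability. Recently, Jeong \cite{J} showed that every equivariant solution of finite energy scatters to the static solution of the same degree.

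Much less is known about the full system. It can lose hyperbolicity \cite{CB,W}, so one cannot expect a theory for all data like the one in \cite{GG,J}. Wong \cite{W} proved local well-posedness for almost stationary data. To our knowledge, Theorem \ref{main-th} is the first global existence result for an open set of topologically nontrivial data for \eqref{main}, and the first asymptotic stability result for the skyrmion outside of symmetry. Unlike \cite{Li,GG,J}, it is restricted to a neighborhood of $Q$.

The arguments in \cite{Li,GG,J} rest on a change of unknown that makes the equation semilinear, and this is not available here. There are three new difficulties. First, the system has several characteristic speeds, which vary by an amount of order one across the skyrmion, so trapping has to be excluded. Secondly, there are six zero modes, three of which decay only like $r^{-2}$. Thirdly, the angular velocity is not expected to be square integrable in time, and its decay is a nonlinear effect.

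We borrow several ideas. The boosted, rigidly rotating ansatz appears in Schroers \cite{Sch}. Our pointwise estimates use the positivity of the retarded fundamental solution, as in John \cite{Jo}. The passage from nontrapping to high frequency local energy decay follows the positive commutator method; see \cite{MST} for scalar equations. The reduction to a linear rigidity theorem by compactness is in the spirit of Martel and Merle \cite{MM}. The control of an acceleration by the total radiated energy goes back to Komech, Spohn, and Kunze \cite{KSK}. For the stability of solitons in other relativistic models, see \cite{LOS,LPPSS}. The only spectral information we import is the equivariant result of \cite{CDSS}.

\subsection{Outline of the paper}

In section 2, we build an approximate solution by patching moving and spinning skyrmions along outgoing light cones, and we reduce global existence to an a priori bound. Section 3 contains notation and tools. Section 4 proves orbital stability and pointwise estimates. Section 5 controls the highest derivatives, and section 6 controls the solution near its center in terms of the angular velocity. In section 7, we estimate the angular velocity and finish the proof. The appendix establishes two properties of $Q$: nondegeneracy and absence of trapping.

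\section{Preliminaries}

\subsection{The local theory and the linearization at the skyrmion}

Let $\Box=\p_t^2-\Delta$, and introduce the $4\times4$ matrices
\[
g^{\mu\nu}(p)=\frac{\p^2\mathcal L}{\p p_\mu\p p_\nu}=\mathbf m^{\mu\nu}I+h^{\mu\nu}(p),\qquad (g^{\mu\nu})^T=g^{\nu\mu},
\]
where $h$ is quadratic in $p$. Then
\[
\cE(U)=-\Box U+\bN(U),\qquad\bN(U)=h^{\mu\nu}(\p U)\p_\mu\p_\nu U+\Lambda(\p U)U.
\]
Every monomial in $\vec\bN(U)$ has at least three factors. At most one of these is a component of $\vec U$, and the others are first or second derivatives of $U$. Also, $U\cdot\cE(U)=0$ for every map into $\mathbb S^3$.

One checks that $-g^{00}\ge I$ and $g^{ij}\eta_i\eta_j\ge(1-|p_0|^2)|\eta|^2I$. Hence \eqref{main}, viewed as a system for $U-Q\in\R^4$, is locally well-posed in $H^{s+1}\times H^s$, $s>5/2$, as long as $\sup|U_t|<1$ (see \cite{HKM,W}). The constraint $|U|=1$ propagates, because $U\cdot\cE(U)=0$ is a linear homogeneous wave equation for $|U|^2-1$. By the usual energy estimates, the solution can be continued, and stays continuous in the weighted norm of Theorem \ref{main-th}, as long as $|U_t|\le1/2$ and $\|\p U\|_{H^{100}}$ is bounded.

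By \cite{MT}, we have $f'<0$, $f'(0)=-\beta<0$, $r^2f\to\kappa>0$, and $r^3f'\to-2\kappa$. It follows from \eqref{ode} that $Q$ is smooth and that
\begin{equation}\label{tail}
Q^0=1+O(r^{-4}),\qquad\vec Q=\kappa\,\frac x{r^3}+O(r^{-6})\qquad(r\to\infty),
\end{equation}
where the expansions can be differentiated. The linearization of $\cE$ at $Q$ has the form
\[
\bL=\bL_0-M\p_t^2,\qquad\bL_0w=\p_i(g^{ij}\p_jw)+\Lambda w+(\Lambda'\nabla w)Q,\qquad M=-g^{00},
\]
with coefficients evaluated at $\p Q$. Due to \eqref{tail},
\begin{equation}\label{lin-box}
\bL w=0\quad\Longrightarrow\quad|\Box\vec w|\lesssim\jb x^{-5}\sum_{|\al|\le2}|\p^\al w|.
\end{equation}
We call $w$ \textit{tangent} if $Q\cdot w=0$. On tangent fields, $-\bL_0$ is symmetric, with quadratic form
\[
H(w)=\int_{\R^3}\big\{g^{ij}\p_jw\cdot\p_iw-\Lambda|w|^2\big\}dx.
\]
Let $\cZ$ be the six-dimensional space spanned by $\p_jQ$ and by $\omega Q=(0,\omega\vec Q)$, $\omega\in\mathfrak{so}(3)$. By symmetry, $\bL$ vanishes on $\cN:=\cZ+t\cZ$. The next two results are proved in the appendix.

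\begin{prop}\label{coercive}
On tangent fields in $\dot H^1(\R^3)$, the form $H$ is nonnegative and vanishes exactly on $\cZ$. If $\Pi$ is the $\dot H^1$-orthogonal projection onto $\cZ$, then $\|w\|_{\dot H^1}^2\lesssim H(w)+\|\Pi w\|_{\dot H^1}^2$ for such fields.
\end{prop}

For $\zeta=(\zeta_0,\eta)\in\R^4$ and a vector field $X$ on $\R^3$, we set
\[
\bP(x,\zeta)=g^{\mu\nu}(\p Q(x))\zeta_\mu\zeta_\nu,\qquad\mathcal D_X=\p_iX^k\,\eta_k\,\p_{\eta_i}-X\cdot\nabla_x.
\]

\begin{prop}\label{nontrap}
There exist a bounded smooth vector field $X$ and a continuous function $c_0>0$ on $\R^3$ such that
\[
(\mathcal D_X\bP)(x,\zeta)\psi\cdot\psi\ge c_0(x)|\zeta|^2|\psi|^2\qquad\text{whenever }\psi\in\R^4\text{ and }\bP(x,\zeta)\psi=0.
\]
\end{prop}

\subsection{The approximate solution and the reduction to an a priori bound}

Fix $N=100$. Let $U$ be a solution on $[0,T]$, $T\ge1$, with data as in Theorem \ref{main-th}, and assume that
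\begin{equation}\label{H1}
\dist(t)\le\sqrt\e,\qquad0\le t\le T.
\end{equation}
Let $Q^t=\bar R(t)Q(\cdot-\bar x(t))$ attain the infimum in $\dist(t)$. If $|t-t'|\le1$, then $Q^t-Q^{t'}=O(\sqrt\e)$ in $L^2$ of every unit ball. Therefore, the parameters of these two skyrmions differ by $O(\sqrt\e)$. Likewise, $(\bar x(0),\bar R(0))=(0,I)+O(\e)$.

For $n\in\mathbb Z$ and $\bp=(\xi,v,R,\omega)\in\R^3\times\{|v|<1\}\times SO(3)\times\mathfrak{so}(3)$, define
\begin{equation}\label{S}
S_{n,\bp}(t,x)=R\,(I+\tau\omega)\,Q(y),
\end{equation}
where $(\tau,y)$ are the coordinates of $(t-n,x-\xi)$ in the Lorentz frame of velocity $v$. As $\omega Q$ and $t\omega Q$ solve the linearized equation, $\cE(S_{n,\bp})$ vanishes to second order at $\omega=0$. The differential of $\bp\mapsto S_{n,\bp}$ at $(0,0,I,0)$ is an isomorphism onto $\cN$. Free motion during one unit of time is described by
\[
\Phi\bp=\big(\xi+v,\ v,\ R\exp(\sqrt{1-|v|^2}\,\omega),\ \omega\big).
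\]

For $n\le0$, let $\bp_n=(0,0,I,0)$. For $1\le n\le T$, let $\bp_n=(\xi_n,v_n,R_n,\omega_n)$ minimize
\begin{equation}\label{fit}
\int_{|x-\bar x(n)|<1}\Big\{|U-S_{n,\bp}|^2+|\p_t(U-S_{n,\bp})|^2\Big\}(n,x)\,dx
\end{equation}
in a small fixed neighborhood of $(\bar x(n),0,\bar R(n),0)$. The minimizer lies within $O(\sqrt\e)$ of this point. We write $S_n=S_{n,\bp_n}$ and measure the deviation from free motion by
\[
a_n=\sum_{|m-n|\le4,\ m\le T}\big(|\bp_m-\Phi\bp_{m-1}|+|\omega_m|^2\big)=O(\sqrt\e).
\]
Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\chi_n=\chi(t-n-\jb{x-\xi_n})$. The approximate solution $V$ and the error $\phi$ are
\begin{equation}\label{V}
W=Q+\sum_{1\le n\le T}\chi_n\,(S_n-S_{n-1}),\qquad V=\frac W{|W|},\qquad\phi=U-V.
\end{equation}

Let $\xi(t)$ be the piecewise linear curve with $\xi(n+1)=\xi_n$, so that $|\xi'|\lesssim\sqrt\e$. The \textit{retarded time} $u=u(t,x)$ is defined by $t-u=|x-\xi(u)|$. We set
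\[
\nu(t,x)=\lfloor u(t,x)\rfloor,\qquad\rho(t,x)=\jb{x-\xi(t)},\qquad\Omega_n=\{\nu=n,\ 0\le t\le T\}.
\]
None of $V,\nu,\rho$ changes on $[0,T]$ when $T$ is increased. Writing $|\p^{\le j}\phi|=\sum_{|\al|\le j}|\p^\al\phi|$, the quantities to be controlled are
\[
b_n=a_n+\sup_{\Omega_n}\rho^{5/6}|\p^{\le4}\phi|,\qquad\cH=\sup_{0\le t\le T}\sum_{1\le|\al|\le N+1}\|\p^\al\phi(t)\|_{L^2}.
\]
A supremum over the empty set is zero.

\begin{theorem}\label{apriori}
There is an absolute constant $C$ such that, if $\e$ is small enough, then \eqref{H1} and
\begin{equation}\label{H2}
\|b\|_{\ell^2(\mathbb Z)}+\cH\le\log(1/\e)
\end{equation}
imply $\sup_{[0,T]}\dist(t)\le C\e$ and $\|b\|_{\ell^2(\mathbb Z)}+\cH\le C$.
\end{theorem}

\section{Notation and analytic tools}

\subsection{Conventions}

Until the end of subsection \ref{closing}, we assume \eqref{H1} and \eqref{H2}. Implicit constants never depend on $T$ or $\e$. By $o(1)$ we mean a quantity bounded by $C\e^c$ with $c>0$; in particular, $o(1)\log(1/\e)=o(1)$. The number $\e$ is chosen small after all other parameters have been fixed.

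For a sequence $c=(c_n)$, we write $\|c\|$ for its $\ell^2$ norm, and $c_\nu$ for the function $(t,x)\mapsto c_{\nu(t,x)}$. Double integrals and the norm of $L^2_{t,x}$ are taken over $[0,T]\times\R^3$. A \textit{box} is a unit cube in this slab. Since
\[
t-n-|x-\xi(n)|=(u-n)(1+o(1)),
\]
the set $\Omega_n$ lies within distance $2$ of the light cone with vertex $(n,\xi(n))$, and on it $\rho\sim\jb{x-\xi(n)}\sim\jb{t-n}$. Consequently,
\begin{equation}\label{shell}
\sup_t\int_{\{\nu=n\}}\rho^{-2}dx\lesssim1,\qquad\iint_{\Omega_n\cap\{\rho\ge\rho_0\}}\rho^{-p}\lesssim\rho_0^{3-p}\quad(p>3,\ \rho_0\ge1).
\end{equation}

\subsection{Toolbox}

We denote the retarded solution of the wave equation by
\[
GF(t,x)=\int_{\R^3}\frac{F(t-|x-x'|,x')}{4\pi|x-x'|}\,dx'.
\]
Functions given for $t\ge0$ are extended by zero.

\begin{lemma}\label{kirchhoff}
If $p>2$ and $|F|\le c_\nu\rho^{-p}$, then
\[
|GF|\lesssim\sum_{j\ge0}\frac{\jb j^{2-p}}{\rho+j}\,c_{\nu-j}\lesssim\rho^{-9/10}\sum_{j\ge0}\jb j^{19/10-p}c_{\nu-j}.
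\]
A free wave $z$ with $|\p^{\le1}z(0,x)|\lesssim\jb x^{-3}$ satisfies $|z|\lesssim\jb\nu^{-1}\rho^{-1}$.
\end{lemma}

\begin{proof}
The part of $F$ supported in $\Omega_m$ contributes at $(t,x)$ only if $j:=\nu(t,x)-m\ge0$. It is dominated by a multiple of $c_m\jb{x-\xi(m)}^{-p}$, restricted to a $2$-neighborhood of the cone with vertex $(m,\xi(m))$. This majorant is radial about $\xi(m)$. With $d=|x-\xi(m)|$, the formula for radial solutions bounds the contribution by a multiple of
\[
\frac{c_m}{2d}\int_{t-m-d}^{t-m+d}\jb s^{1-p}ds\lesssim c_m\frac{\jb{t-m-d}^{2-p}}{\jb{t-m}}\sim c_m\frac{\jb j^{2-p}}{\rho+j}.
\]
For the last claim, Kirchhoff's formula gives $|z|\lesssim\jb{t+r}^{-1}\jb{t-r}^{-1}$, and $\jb{t-r}\sim\jb\nu$.
\end{proof}

Next, suppose that near the cone $t=r$ the function $z$ is the sum of a smooth homogeneous function of degree $-1$ in $(t,x)$ and a symbol of order $-2$. On the support of $\chi'(t-\jb x)$, Euler's identity gives $(\p_t+\p_r+r^{-1})z=O(r^{-3})$. Therefore,
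\begin{equation}\label{cone}
[\Box,\chi(t-\jb x)]z=2\chi'\,(\p_t+\p_r+r^{-1})z+O(r^{-3})=O(r^{-3})\qquad(r\to\infty),
\end{equation}
and the same bound holds for all derivatives.

We call a weight $\varpi>0$ \textit{temperate} if $\varpi(x)\le C\jb{x-x'}^C\varpi(x')$. If $q_0$ and $q_1$ are smooth symbols of orders $0$ and $1$, the weights $\varpi,\varpi_1$ are temperate, and $|h|+|\nabla h|\le\varpi_1$, then
\begin{equation}\label{calderon}
\|\varpi\,q_0(D)z\|_{L^2}\lesssim\|\varpi z\|_{L^2},\qquad\|\varpi\,[h,q_1(D)]z\|_{L^2}\lesssim\|\varpi\varpi_1z\|_{L^2}.
\end{equation}
Without weights, the second bound is the Calder\'on-Coifman-Meyer commutator estimate \cite{T}. The weights are inserted by splitting $\R^3$ into unit cubes, because the kernels decay rapidly away from the origin.

Finally, we use the Gagliardo-Nirenberg inequality on a box:
\begin{equation}\label{GN}
\|\p^{\al_1}z\cdots\p^{\al_j}z\|_{L^2}\lesssim\|z\|_{L^\infty}^{j-1}\|z\|_{H^k},\qquad|\al_1|+\dots+|\al_j|\le k.
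\end{equation}

\section{Energy-type and pointwise arguments}

\subsection{Estimates for the approximate solution}

\begin{lemma}\label{lem-V}
For every multi-index $\al$, we have
\begin{align}
|\p^\al(V-S_\nu)|&\lesssim a_\nu\rho^{-1},\qquad|\p^\al\cE(V)|\lesssim a_\nu\rho^{-3},\label{V1}\\
|\p^\al\p V|&\lesssim\rho^{-3}+a_\nu\rho^{-1},\label{V2}\\
|\p^\al(V-Q^{t_0})|&\lesssim\sqrt\e\,\rho^{-1}\qquad\text{at }t=t_0,\label{V3}
\end{align}
where $Q^{t_0}$ is regarded as a static map. In particular, $|\p^\al\p_tV|\lesssim\sqrt\e\,\rho^{-1}$.
\end{lemma}

\begin{proof}
On $\Omega_n$, omitting the indices outside $[1,T]$, we have
\[
W=S_{n-3}+\sum_{m=n-2}^{n+1}\chi_m(S_m-S_{m-1}).
\]
For each of the maps involved, $\jb y\sim\rho$ and $|\tau|\lesssim\rho$ there. Let $O_k$ denote a function whose derivatives of order $j$ are $O(\rho^{-k-j})$. Then $S_m^0=1+O_4$ and $\vec S_m=O_2+|\omega_m|O_1$.

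The maps $S_{m-1}$ and $S_{m,\Phi\bp_{m-1}}$ have the same coordinate $y$. They differ by $(0,(B_0+\tau B_1)\vec Q(y))$, with constant matrices $B_0,B_1=O(|\omega_{m-1}|^2)$. Differentiating \eqref{S} in $\bp$ and using \eqref{tail}, we deduce
\[
S_m^0-S_{m-1}^0=a_nO_4,\qquad\vec S_m-\vec S_{m-1}=a_n(z_m+O_2),
\]
where $z_m=O_1$ is homogeneous of degree $-1$ in $(t-m,x-\xi_m)$ for large $\rho$. It follows that $|W|^2-1=O(a_n\rho^{-2})$ and
\begin{equation}\label{V-W}
\vec V-\vec W=O(a_n\rho^{-3}),
\end{equation}
along with all derivatives. This proves the first bound in \eqref{V1}. It also gives \eqref{V2}, since $|\omega_n|\rho^{-2}\le\rho^{-3}+|\omega_n|^2\rho^{-1}$. For $S_n$ at time $t_0$, both $R_n-\bar R(t_0)$ and $y-(x-\bar x(t_0))$ are $O(\sqrt\e\,\rho)$, which yields \eqref{V3}.

Only terms of degree at least two in $\omega_{n-3}$ survive in $\vec\cE(S_{n-3})$. They come from $\vec\bN$, so they are $O(a_n\rho^{-3})$. The same bound holds for $\vec\bN(V)-\vec\bN(S_{n-3})$ and, by \eqref{cone} and \eqref{V-W}, for $\Box(\vec V-\vec S_{n-3})$. This takes care of $\vec\cE(V)$ and its derivatives. The component $\cE^0(V)$ is clearly $O(a_n)$ for bounded $\rho$, and for large $\rho$ it is determined by $V\cdot\cE(V)=0$.
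\end{proof}

By \eqref{H1} and \eqref{V3}, $\phi=O(\sqrt\e)$ in $L^2$ of every box. By \eqref{H2}, its derivatives up to order $N-1$ are $O(\log(1/\e))$. Interpolating, first between these two bounds and then with $|\p^{\le4}\phi|\le b_\nu\rho^{-5/6}$, we find
\begin{equation}\label{small}
|\p^{\le N-2}\phi|=o(1),\qquad|\p^{\le4}\phi|\le o(1)\rho^{-4/5}.
\end{equation}
Conservation of energy, \eqref{V2}, and \eqref{shell} give
\begin{equation}\label{low-energy}
\sup_t\|\p\phi(t)\|_{L^2}\lesssim1+\|a\|.
\end{equation}

\subsection{Orbital stability}

\begin{prop}\label{orbital}
We have $\dist(t)\lesssim\e$ on $[0,T]$.
\end{prop}

\begin{proof}
Fix $t$ and use the symmetries to assume $Q^t=Q$. Then $w=U(t)-Q$ satisfies $\Pi w=0$ and $Q\cdot w=-|w|^2/2$. By \eqref{V3} and \eqref{small}, $\|w\|_{C^1}=o(1)$. Due to the equation for $Q$, the linear term in the Taylor expansion of the static energy is $\int\Lambda Q\cdot w=-\frac12\int\Lambda|w|^2$. Therefore,
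\[
E[U]-E[Q]\ge\tfrac12\|U_t\|_{L^2}^2+\tfrac12H(w)-o(1)\|w\|_{\dot H^1}^2.
\]
The field $w+|w|^2Q/2$ is tangent and differs from $w$ by $o(1)\|w\|_{\dot H^1}$ in $\dot H^1$. Proposition \ref{coercive} now gives $E[U]-E[Q]\gtrsim\dist(t)^2$. The same expansion, applied to the initial data, gives $E[U]-E[Q]\lesssim\e^2$.
\end{proof}

\subsection{Pointwise estimates for the error}

Let $\rho_1$ be a large constant, to be fixed in the next section, and define
\[
k_n=\sup_{\Omega_n}\rho^{9/10}|\phi|,\qquad l_n=a_n+\sup_{\Omega_n\cap\{\rho\le\rho_1\}}\rho^{5/6}|\p^{\le3}\phi|\le b_n.
\]
By the local theory, $\|k\|<\infty$. The source term is
\[
F:=\Box\vec\phi=\vec\bN(U)-\vec\bN(V)+\vec\cE(V).
\]
Each monomial of $\vec\bN(U)-\vec\bN(V)$, or of a first derivative of it, contains three factors bounded respectively by
\[
|\p^{\le3}\phi|,\qquad\rho^{-3}+\min\{b_\nu\rho^{-5/6},\,o(1)\rho^{-4/5}\},\qquad\rho^{-2}+o(1)\rho^{-4/5}.
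\]
Any other factors are bounded. Hence
\begin{equation}\label{source}
|\p^{\le1}F|\lesssim a_\nu\rho^{-3}+\rho^{-14/5}|\p^{\le3}\phi|+o(1)\,b_\nu^2\,\rho^{-37/15}\lesssim b_\nu\rho^{-37/15}.
\end{equation}
Accordingly, we can split $F=F_1+F_2$, with
\begin{equation}\label{split}
|F_1|\lesssim(l_\nu+\rho_1^{-1/2}b_\nu)\rho^{-3},\qquad|F_2|\le o(1)\,b_\nu^2\,\rho^{-37/15}.
\end{equation}
In Lemma \ref{kirchhoff}, the kernel corresponding to $F_2$ is $\jb j^{-17/30}\in\ell^2$, and it acts on a sequence of size $o(1)$ in $\ell^1$. Adding the contribution of the initial data, we obtain a sequence $d_n\ge\jb n^{-1}$ such that
\begin{equation}\label{duhamel}
|\vec\phi-GF_1|\lesssim d_\nu\rho^{-9/10},\qquad\|d\|\lesssim1.
\end{equation}
The kernel corresponding to $F_1$ is $\jb j^{-11/10}\in\ell^1$. Once $\rho$ exceeds an absolute constant, we have $U^0,V^0\ge1/2$, and so $|\phi^0|\lesssim|\vec\phi|$. For the remaining $\rho$, we have $|\phi^0|\le l_\nu$. We conclude that
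\begin{equation}\label{k-bound}
\|k\|\lesssim1+\|l\|+\rho_1^{-1/2}\|b\|,
\end{equation}
with a constant independent of $\rho_1$.

We will also need an energy bound for parts of the source. Let $\vartheta(t,x)$ satisfy $|\p^{\le1}\vartheta|\lesssim1$. Then $\p_tG(\vartheta F)$ is the sum of $G(\p_t(\vartheta F))$ and the free wave with data $(0,\vartheta F(0))$. As above, $|\p_tG(\vartheta F)|\lesssim b'_\nu\rho^{-9/10}$, where $b'$ is independent of $\vartheta$ and $\|b'\|\lesssim1+\|b\|$. The energy identity yields
\begin{equation}\label{rad-energy}
\sup_t\|\p G(\vartheta F)(t)\|_{L^2}^2\lesssim\iint_{\operatorname{supp}\vartheta}b_\nu b'_\nu\,\rho^{-10/3}.
\end{equation}

\section{Top order analysis}

Here we prove an estimate that loses no derivatives. Set
\[
Y=\|\rho^{-7/10}\p^{\le N+1}\phi\|_{L^2_{t,x}},\qquad Z=\|\rho^{-7/10}\p^{\le N}\phi\|_{L^2_{t,x}}+\|a\|.
\]

\begin{prop}\label{top}
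We have $Y+\cH\lesssim1+\|a\|+\|k\|$.
\end{prop}

We commute the equation only with $\p_t$, since time derivatives of the coefficients are small. Throughout this section, $\psi=\p_t^N\phi$, the coefficients $g$ and $h$ are evaluated at $\p U$, and $\mathcal P=\p_\mu g^{\mu\nu}\p_\nu$. By Lemma \ref{lem-V} and \eqref{small},
\begin{equation}\label{coef}
|\p^{\le1}h|\lesssim\rho^{-6}+o(1)\rho^{-8/5},\qquad|\p_th|\le o(1)\rho^{-8/5},\qquad|\p^{\le1}(U-(1,0))|\lesssim\rho^{-4/5}.
\end{equation}

\subsection{The commuted equation and the energy estimate}

Applying $\p_t^N$ to the identity $\cE(U)-\cE(V)=-\cE(V)$, we obtain
\begin{equation}\label{commuted}
\mathcal P\psi=\mathcal R-(\p_t\lambda)U,\qquad\lambda=\p_t^{N-1}\big(\Lambda(\p U)-\Lambda(\p V)\big).
\end{equation}
We claim that
\begin{equation}\label{remainders}
\begin{gathered}
\|\rho^{7/10}\mathcal R\|_{L^2_{t,x}}+\|\p^{\le1}(U\cdot\psi)\|_{L^2_{t,x}}\lesssim Z+o(1)Y,\\
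\|\lambda\|_{L^2_{t,x}}\lesssim Z,\qquad\|\p_t\lambda\|_{L^2_{t,x}}\lesssim Y.
\end{gathered}
\end{equation}
The term $\p_t^N\cE(V)$ in $\mathcal R$ is handled by \eqref{V1} and \eqref{shell}. All other terms are products of at least three factors $\p^\al\p V$ or $\p^\al\phi$, with at most $N+1$ derivatives on any $\phi$. Consider them on a box.

For a term containing $\phi$ at least twice, we apply \eqref{GN} to $z=(\p^\al\phi)_{|\al|\le2}$ and get the bound $o(1)\rho^{-8/5}\|\phi\|_{H^{N+1}}$. If a term is linear in $\phi$ and has $N+1$ derivatives on $\phi$, then one of the commuted derivatives $\p_t$ has fallen on $V$, so its coefficient is $o(1)\rho^{-2}$. The remaining linear terms are $O(\rho^{-2}\|\phi\|_{H^N})$. Summing over boxes proves the bound for $\mathcal R$. The bounds for $\lambda$ are obtained in the same way, with one decaying factor fewer. So is the bound for $U\cdot\psi$, because $V\cdot\phi=-|\phi|^2/2$ implies
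\[
U\cdot\psi=\phi\cdot\psi-\tfrac12\p_t^N|\phi|^2-[\p_t^N,V\cdot]\phi.
\]

We recover the other derivatives from $\psi$. For $|\al|=N-1$, the equation and \eqref{small} give
\[
|g^{\mu\nu}\p_\mu\p_\nu\p^\al\phi|\lesssim|\p^{\le N-1}\p\phi|+\rho^{-2}|\phi|+a_\nu\rho^{-3}.
\]
We use interior estimates on unit balls for the elliptic system $g^{ij}\p_i\p_j$, with induction on the number of spatial derivatives. At fixed time, the lower order terms are absorbed by interpolation between $\cH$ and \eqref{low-energy}. The outcome is
\begin{equation}\label{elliptic}
Y\lesssim\|\rho^{-7/10}\p\psi\|_{L^2_{t,x}}+Z,\qquad\cH\lesssim\sup_t\|\p\psi(t)\|_{L^2}+1+\|a\|.
\end{equation}

Now multiply \eqref{commuted} by $\psi_t$. By \eqref{coef} and \eqref{remainders}, the quantity
\[
\int\big\{-g^{00}\psi_t\cdot\psi_t+g^{ij}\p_j\psi\cdot\p_i\psi\big\}dx
\]
changes by $O(YZ+o(1)Y^2)$ over $[0,T]$. By G\aa rding's inequality, it controls $\|\p\psi\|_{L^2}^2$ up to a multiple of $\|\psi\|_{L^2}^2$, which is again of lower order. Therefore,
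\begin{equation}\label{energy}
\cH^2\lesssim1+Z^2+YZ+o(1)Y^2.
\end{equation}

\subsection{A multiplier for the far region}

We abbreviate
\[
\Err=\cH^2+Z^2+YZ+o(1)Y^2,\qquad m_L=\jb{(x-\xi(t))/L}^{-7/5},
\]
where $L$ is large. Constants in front of $\Err$ may depend on $L$; the others do not.

Every multiplier $\cT$ below is a scalar spatial operator of order at most one with bounded coefficients. By \eqref{calderon} and \eqref{coef}, $U\cdot\cT\psi-\cT(U\cdot\psi)$ is $O_L(Z)$ in $L^2_{t,x}$. We pair \eqref{commuted} with $\cT\psi$ and use \eqref{remainders} to obtain
\begin{equation}\label{mult}
\iint g^{\mu\nu}\p_\nu\psi\cdot\p_\mu(\cT\psi)=O_L(\Err).
\end{equation}
If $\cT$ is skew-adjoint on $L^2(\R^3)$, this reads
\begin{equation}\label{skew}
\iint\Big\{g^{\mu\nu}\p_\nu\psi\cdot[\p_\mu,\cT]\psi+\frac12[g^{\mu\nu},\cT]\p_\nu\psi\cdot\p_\mu\psi\Big\}=O_L(\Err).
\end{equation}

The motion of the center spoils the sign of the usual radial multiplier, so we localize in the direction of the frequency. Choose real even symbols $q_1,q_2,q_3$ of order zero, with $q_j$ supported in $\{|\eta|\ge1,\ |\eta_j|\ge|\eta|/2\}$ and $\sum q_j=1$ for $|\eta|\ge2$. Put
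\[
\psi_j=q_j(D)\psi,\qquad\Gamma_j=\int_0^{x_j-\xi_j(t)}\jb{s/L}^{-7/5}ds,\qquad\Gamma_j'=\p_j\Gamma_j,
\]
where $\xi_j(t)$ is the $j$th coordinate of $\xi(t)$. Then $|\Gamma_j|\lesssim\min\{\rho,L\}$, $\Gamma_j'\ge m_L$, and $|\p\Gamma_j'|\lesssim\Gamma_j'/L$. The weights $\Gamma_j'$, $m_L$, and $\min\{\rho,L\}$ are temperate uniformly in $L$. Define
\[
I_j=\iint\Gamma_j'|\p_j\psi_j|^2,\qquad I=\iint\rho^{-5}|\p\psi|^2.
\]

The support of $q_j$ and \eqref{calderon} give $\iint\Gamma_j'(|\psi_j|^2+|\nabla\psi_j|^2)\lesssim I_j$. We apply \eqref{mult} with $\cT=q_j(D)\Gamma_j'q_j(D)$ to include the time derivative:
\begin{equation}\label{slab}
\iint\Gamma_j'|\p^{\le1}\psi_j|^2\lesssim I_j+I+C_L\Err.
\end{equation}
Next, we apply \eqref{skew} with
\[
\cT=\sum_jq_j(D)\big(\Gamma_j\p_j+\tfrac12\Gamma_j'\big)q_j(D).
\]
The Minkowski part of $g$ contributes
\[
\sum_jI_j+O\big(L^{-1}+\sup|\xi'|\big)\sum_j\iint\Gamma_j'|\p^{\le1}\psi_j|^2.
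\]
For the terms containing $h$, we use \eqref{calderon} and the identity $[h,q_j]\p_j=[h,q_j\p_j]+q_j\,(\p_jh)$. They are bounded by a multiple of
\[
\iint\min\{\rho,L\}\big(\rho^{-6}+o(1)\rho^{-8/5}\big)|\p^{\le1}\psi|^2\lesssim I+C_L\Err.
\]
Together with \eqref{slab}, this shows that $\sum I_j\lesssim I+C_L\Err$ for large $L$. We thus control $\iint m_L|\nabla\psi|^2$, because the frequencies $|\eta|\le2$ contribute $O_L(Z^2)$. One more application of \eqref{mult}, with $\cT=m_L$, controls $\psi_t$. Hence there is an absolute constant $C_0$ such that, for all large $L$,
\begin{equation}\label{far}
\iint m_L|\p\psi|^2\le C_0I+C_L\Err.
\end{equation}

\subsection{A multiplier for the core}

Let $X$ be as in Proposition \ref{nontrap}, $\vartheta_L=1-\chi(r/L-1)$, and $X_L=\vartheta_LX$. Since $X$ is bounded, $\mathcal D_{X_L}\bP=\vartheta_L\mathcal D_X\bP+O(|\zeta|^2/L)$. By compactness of $\{|x|\le3L,\ |\zeta|=1\}$, there is a constant $K_L$ for which the matrix inequality
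\begin{equation}\label{finsler}
\mathcal D_{X_L}\bP+K_L|\zeta|^{-2}\bP^2\ge(\vartheta_Lc_0-C/L)|\zeta|^2,\qquad|x|\le3L,
\end{equation}
holds.

From now on, $X_L$, $\vartheta_L$, and $c_0$ are evaluated at $x-\xi(t)$. With $\cT=X_L\cdot\nabla+\frac12\operatorname{div}X_L$, the identity \eqref{skew} becomes
\begin{equation}\label{core-form}
\iint\big\{2\,\p_iX_L^k\,g^{i\nu}\p_\nu\psi\cdot\p_k\psi-(X_L\cdot\nabla g^{\mu\nu})\p_\nu\psi\cdot\p_\mu\psi\big\}=O_L(\Err).
\end{equation}
By \eqref{V3} and \eqref{small}, the symbol of this form is $\mathcal D_{X_L}\bP$ and the symbol of $-\mathcal P$ is $\bP$, up to a translation, a rotation of the target, and $o(1)|\zeta|^2$.

Take a partition of unity $\sum\theta_i^2=1$ subordinate to space-time balls whose radius is small in terms of $L$. The balls meeting $t=0$ or $t=T$ contribute $O_L(\cH^2)$. On each of the other balls that meets $\{|x-\xi(t)|\le2L\}$, we freeze the coefficients and apply Plancherel's theorem and \eqref{finsler} to $\theta_i\psi$. As $\mathcal P$ is in divergence form, freezing produces only an arbitrarily small multiple of $\|\p(\theta_i\psi)\|_{L^2}^2$. Up to these errors and $O_L(Z^2)$, the term involving $\bP^2$ is bounded by a multiple of
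\[
K_L\sum_i\|\mathcal P(\theta_i\psi)\|_{H^{-1}(\R^4)}^2.
\]
This is $O_L(\Err)$ by \eqref{commuted} and \eqref{remainders}; note that only $\lambda$, and not $\p_t\lambda$, is needed in $L^2$. We arrive at
\[
\iint\vartheta_Lc_0|\p\psi|^2\le\frac CL\iint m_L|\p\psi|^2+C_L\Err.
\]
Choose $\rho_2$ so that $\rho^{-5}\le m_L/(4C_0)$ for $\rho\ge\rho_2$ and all $L\ge1$. On $\{\rho\le\rho_2\}$, the function $c_0$ has a positive lower bound. Hence, for $L$ large,
\begin{equation}\label{near}
I\le\frac1{2C_0}\iint m_L|\p\psi|^2+C_L\Err.
\end{equation}

\begin{proof}[Proof of Proposition \ref{top}]
Fix $L$ so that \eqref{far} and \eqref{near} hold. With \eqref{elliptic}, they give $Y^2\lesssim\Err$. By \eqref{energy}, it follows that $Y+\cH\lesssim1+Z$. Due to \eqref{shell}, $\|\rho^{-7/10}\phi\|_{L^2_{t,x}}\lesssim\|k\|$. Interpolation on boxes then gives $Z\le\delta Y+C_\delta\|k\|+\|a\|$ for every $\delta>0$, which finishes the proof.
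\end{proof}

On a box, $H^{101}\subset C^{98}$, so $\|\phi\|_{C^4}\lesssim\|\phi\|_{L^\infty}^{47/49}\|\phi\|_{H^{101}}^{2/49}$. Since $\frac9{10}\cdot\frac{47}{49}-\frac7{10}\cdot\frac2{49}>\frac56$, and each box meets a bounded number of the sets $\Omega_n$, we infer that $\|b\|\lesssim\|a\|+\|k\|+Y$. We combine this with Proposition \ref{top} and \eqref{k-bound}, and we now fix $\rho_1$ large enough to obtain
\begin{equation}\label{reduction}
\|b\|+\cH\lesssim1+\|l\|.
\end{equation}

\section{Low order analysis near the center}

\subsection{A rigidity lemma for the linearized equation}

Condition (c) below expresses the absence of incoming radiation.

\begin{lemma}\label{liouville}
Let $w\in C^3(\R^{3+1})$ be a tangent solution of $\bL w=0$, polynomially bounded together with its derivatives up to order three. Assume that:
\begin{enumerate}
\item[(a)] $w(t,x)=O(\jb t^{8/3})$ for each fixed $x$;
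\item[(b)] for $|t|\le1$, we have $|w|\lesssim\jb x^{2/3}$, and the mean of $\vec w$ on $\{|x|=r\}$ tends to zero as $r\to\infty$;
\item[(c)] whenever $\hat\sigma\in C_c^\infty(\R\setminus\{0\})$, the time convolution $\psi=\sigma*w$ satisfies $|\psi|\lesssim_\sigma\jb t^{2/3}$ and $\vec\psi=G\Box\vec\psi$.
\end{enumerate}
Then $w\in\cN$.
\end{lemma}

\begin{proof}
\textit{Step 1: a nonzero frequency produces a mode.} Suppose that $\lambda\ne0$ lies in the support of the Fourier transform of $w$ in time. Then there are functions $\psi_j=\sigma_j*w\ne0$ as in (c), with time frequencies within $1/j$ of $\lambda$. Pick a point where $|\psi_j|\jb{t/j}^{-2/3}$ exceeds half of its supremum. After a time translation and a normalization, we have
\[
|\psi_j(0,x_j)|=1,\qquad|\psi_j|\lesssim\jb{t/j}^{2/3}.
\]
The frequency localization gives the same upper bound for all time derivatives of $\psi_j$ and for $j(\p_t-i\lambda)\psi_j$. Elliptic regularity extends it to spatial derivatives. By (c) and \eqref{lin-box},
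\[
|\vec\psi_j(0,x)|\lesssim\int\frac{\jb{x-x'}^{2/3}}{|x-x'|}\jb{x'}^{-5}dx'\lesssim\jb x^{-1/3}.
\]
As $\psi_j$ is tangent, the points $x_j$ stay bounded. A subsequence therefore converges locally to $e^{i\lambda t}z(x)$, where $z\ne0$ is tangent, has bounded derivatives, and satisfies
\[
\bL_0z+\lambda^2Mz=0,\qquad\vec z=\frac{e^{-i\lambda r}}{4\pi r}*F_0,\qquad F_0=O(\jb x^{-5}).
\]

\textit{Step 2: there is no such mode.} The last formula gives, with $\theta=x/r$ and a continuous amplitude $\al$,
\[
re^{i\lambda r}\vec z\to\al(\theta),\qquad re^{i\lambda r}\p_j\vec z\to-i\lambda\theta_j\al(\theta)\qquad(r\to\infty).
\]
Pairing the equation with $\bar z$ shows that $\operatorname{Im}\int_{|x|=r}\theta_i\,g^{ij}\p_jz\cdot\bar z=0$ for every $r$. Hence $\al=0$.

The equation commutes with the action $z\mapsto Oz(O^{-1}\cdot)$ of $SO(3)$. On each sphere, an isotypic component of $z$ belongs to a fixed finite-dimensional space. It therefore solves a linear system of ordinary differential equations in $r>0$, with invertible leading coefficient. For large $r$, we eliminate $z^0$ by tangency and find that $\mathsf z=r\vec z$ satisfies
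\[
\mathsf z''+\lambda^2\mathsf z=O(r^{-2})(|\mathsf z|+|\mathsf z'|),\qquad|\mathsf z|+|\mathsf z'|\to0.
\]
By Gronwall's inequality, the component vanishes for large $r$, and hence for all $r$. Thus $z=0$, a contradiction.

\textit{Step 3: the zero frequency.} It follows that $w$ is a polynomial in $t$. By (a), $w=w_0+tw_1+t^2w_2$, and so
\[
\bL_0w_2=\bL_0w_1=0,\qquad\bL_0w_0=2Mw_2.
\]
Each $w_j$ is tangent and has the properties in (b).

Let $z$ be any such field with $\bL_0z=0$. By elliptic regularity and \eqref{lin-box}, $\Delta\vec z=O(\jb x^{-13/3})$. The difference between $\vec z$ and the corresponding Newtonian potential is harmonic and sublinear, hence constant. The constant is zero, by the condition on the means. Thus $z=O(r^{-1})$ and $\nabla z=O(r^{-2})$, so $H(z)=0$, and Proposition \ref{coercive} gives $z\in\cZ$.

In particular, $w_1,w_2\in\cZ$. With $\vartheta_L=1-\chi(r/L-1)$, we have
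\[
2\int\vartheta_LMw_2\cdot w_2=\int w_0\cdot[\bL_0,\vartheta_L]w_2=O(L^{2/3-4+3}).
\]
Letting $L\to\infty$ gives $w_2=0$, and then $w_0\in\cZ$.
\end{proof}

\subsection{The compactness argument}

We write $|\omega|^2$ for the sequence $(|\omega_n|^2)$, extended by zero for $n>T$.

\begin{prop}\label{compact}
For every $\delta>0$ there is $C_\delta$ such that, if $\e\le1/C_\delta$, then
\[
\|l\|\le\delta\|b\|+C_\delta\big(1+\big\||\omega|^2\big\|\big).
\]
\end{prop}

\begin{proof}
For a nonnegative sequence $c$, let $c_n^*=\sup_m\jb{n-m}^{-2/3}c_m$. Then $\|c^*\|\lesssim\|c\|$. Put $e_n=|\omega_n|^2+d_n+\jb{T-n}^{-1}$, with $d$ as in \eqref{duhamel}. It suffices to show that
\[
l_n\le\delta b_n^*+C_\delta e_n^*\qquad\text{for all }n,\text{ if }\e\le1/C_\delta.
\]
If this fails, there is a sequence of solutions satisfying \eqref{H1} and \eqref{H2} with $\e\to0$, and of indices $n$, such that $\ell:=l_n$ obeys
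\[
b_n^*<\ell/\delta,\qquad e_n^*/\ell\to0.
\]
By \eqref{small}, $\ell\to0$. Since $l_n$ vanishes when $n$ is far from $[0,T]$, it follows that $n\to\infty$ and $T-n\to\infty$. We translate in space-time, rotate the target, and relabel, so that $n=0$, $\xi_0=0$, and $R_0=I$. Then $b_m\lesssim\jb m^{2/3}\ell$ for all $m$. For each fixed $m$, we have $\bp_m\to(0,0,I,0)$ and $(|\omega_m|^2+d_m)/\ell\to0$.

\textit{The limit.} Along a subsequence, $\phi/\ell\to\phi_\infty$ in $C^3_{loc}(\R^{3+1})$, with
\begin{equation}\label{phi-infty}
|\p^{\le3}\phi_\infty|\lesssim\jb{t-r}^{2/3}\jb x^{-5/6}.
\end{equation}
We may also assume that $(\bp_m-\Phi\bp_{m-1})/\ell$ converges for each $m$. As in the proof of Lemma \ref{lem-V}, this implies
\[
\frac{S_m-S_{m-1}}\ell\to K_m=z_m+(t-m)z_m',\qquad z_m,z_m'\in\cZ,
\]
locally smoothly, where $z_m$ and $z_m'$ have norm $O(\jb m^{2/3})$. Each $K_m$ is tangent, so the normalization in \eqref{V} has no effect in the limit. Writing now $\chi_m=\chi(t-m-\jb x)$, we get
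\[
\frac{U-S_0}\ell\to w=\phi_\infty+\tilde w,\qquad\tilde w=\sum_{m\ge1}\chi_mK_m+\sum_{m\le0}(\chi_m-1)K_m.
\]
Locally, $\cE(S_0)$ and $|S_0|^2-1$ are $O(|\omega_0|^2)$, and $S_0\to Q$. Hence $w$ is tangent and $\bL w=0$.

\textit{The hypotheses of Lemma \ref{liouville}.} Condition (a) is clear. For $|t|\le1$, only indices with $|m|\lesssim\jb x$ appear in $\tilde w$, and $|K_m|\lesssim\jb m^{5/3}\jb x^{-2}$. Thus $|\tilde w|\lesssim\jb x^{2/3}$. The modes $\omega Q$ have zero spherical means, and the modes $\p_jQ$ contribute $O(\jb x^{-1/3})$. Together with \eqref{phi-infty}, this gives (b).

By \eqref{split}, $F_2/\ell\to0$ locally uniformly, and so $F_1/\ell\to\Box\vec\phi_\infty$. Moreover, $|F_1|/\ell\lesssim\jb\nu^{2/3}\rho^{-3}$, which is $O(\jb x^{-7/3})$ on any fixed backward light cone. Dominated convergence in \eqref{duhamel} yields
\[
\vec\phi_\infty=G\Box\vec\phi_\infty,\qquad|\Box\vec\phi_\infty|\lesssim\jb{t-r}^{2/3}\jb x^{-3}.
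\]
The vector part of $\p_t^2\tilde w=\sum_m\p_t^2(\chi_mK_m)$ has the same two properties. Indeed, the $m$th term is supported in $\{0\le t-m-\jb x\le1\}$, so it is a retarded solution, and \eqref{cone} applies to it. Also, $|\p_t^2\tilde w|\lesssim\jb{t-r}^{2/3}\jb x^{-1}$. Any $\sigma$ as in (c) is the second derivative of a Schwartz function $\sigma_1$. Therefore $\sigma*w=\sigma*\phi_\infty+\sigma_1*\p_t^2\tilde w$, and (c) follows.

\textit{The contradiction.} Lemma \ref{liouville} gives $w\in\cN$. Let $w_m=\lim(S_m-S_0)/\ell\in\cN$. The first order condition for the minimum in \eqref{fit} passes to the limit. It says that the Cauchy data of $w-w_m$ at time $m$ are orthogonal, in $L^2\times L^2$ of the unit ball, to those of every element of $\cN$. Hence $w=w_m$ for all $m$. As $w_0=0$, we obtain $w=0$, $K_m=0$ for all $m$, and $\phi_\infty=0$. But $K_m=0$ means that $(\bp_m-\Phi\bp_{m-1})/\ell\to0$. Consequently $l_0/\ell\to0$, whereas $l_0=\ell$.
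\end{proof}

\section{The angular velocity and conclusion of the argument}

\subsection{Radiation controls the angular velocity}

The rotating dipole $R_n\vec Q$ has a far field of size $|R_n\omega_n|/r$. Even if $\omega_n$ is constant, the matrix $R_n\omega_n$ changes at the rate $|\omega_n|^2$, and this costs energy. We read off this cost on the last time slice.

\begin{prop}\label{spin}
For every $\delta>0$, if $\e$ is small enough, then $\||\omega|^2\|\le C+\delta\|b\|$.
\end{prop}

\begin{proof}
Let $\rho_0$ and the integer $J$ be large. Set $\vartheta=\chi(\rho/\rho_0-1)$ and
\[
\Psi=\vec V+G((1-\vartheta)F).
\]
By \eqref{source}, $|(1-\vartheta)F|\lesssim\rho_0^2\,b_\nu\rho^{-4}$. The first bound in Lemma \ref{kirchhoff} and \eqref{V1} then give
\begin{equation}\label{Psi-S}
|\Psi-\vec S_\nu|\le c_\nu\rho^{-1},\qquad\|c\|\lesssim\rho_0^2\|b\|.
\end{equation}
On the other hand, $\vec U-\Psi$ is the sum of $G(\vartheta F)$ and a free wave of bounded energy. Use polar coordinates $x=\xi(T)+\lambda\theta$ at time $T$. Conservation of energy, \eqref{rad-energy}, \eqref{shell}, and Hardy's inequality imply
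\begin{equation}\label{Psi-energy}
\|\p_\lambda(\lambda\Psi)\|_{L^2(d\lambda\,d\theta)}\lesssim\|\nabla\Psi(T)\|_{L^2}\lesssim1+\rho_0^{-1/6}\|b\|.
\end{equation}

For $1\le n\le T-1$, let $\bar v_n=(\xi(T)-\xi(n))/(T-n)=o(1)$. On the ray with direction $\theta$, the retarded time equals $n$ at
\[
\lambda_n(\theta)=(T-n)\,\hat\lambda(\bar v_n,\theta),\qquad\text{where}\quad|\bar v_n+\hat\lambda\theta|=1,\quad\hat\lambda>0.
\]
We have $|\bar v_{n+1}-\bar v_n|\lesssim(T-n)^{-1}$ and $\lambda_n-\lambda_{n+1}\sim1$. Put $D_n=R_n\omega_n$. By \eqref{tail}, the leading part of $\tau\vec Q(y)$ is homogeneous of degree $-1$. Hence \eqref{Psi-S} gives
\begin{equation}\label{profile}
(\lambda\Psi)\big|_{\lambda=\lambda_n(\theta)}=D_n\Theta(\theta,v_n,\bar v_n)+O\big(c_n+(T-n)^{-1}\big),
\end{equation}
where $\Theta$ is a smooth $\R^3$-valued function with $\Theta(\theta,0,0)=\kappa\theta$.

Subtract \eqref{profile} at the indices $n$ and $n+J$. Take the norm in $L^2(d\theta)$, and then in $\ell^2$ over $1\le n\le T-J-1$. By the Cauchy-Schwarz inequality, the left-hand side is bounded by $CJ$ times \eqref{Psi-energy}. The increments of $\Theta$ have norm $O(J(1+\|a\|))$, and they are multiplied by $D_{n+J}=o(1)$. Since $\|D\Theta\|_{L^2(d\theta)}\gtrsim|D|$ for every matrix $D$, we obtain
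\begin{equation}\label{D-increment}
\|D_{n+J}-D_n\|_{\ell^2}\lesssim J+\big(J\rho_0^{-1/6}+\rho_0^2\big)\|b\|+o(1).
\end{equation}

By the definitions of $\Phi$ and $a$,
\[
R_n^T(D_{n+J}-D_n)=(\omega_{n+J}-\omega_n)+J\sqrt{1-|v_n|^2}\,\omega_n^2+o(1)\sum_{m=n}^{n+J}a_m.
\]
The first term on the right is antisymmetric. The second is symmetric, with norm comparable to $J|\omega_n|^2$. We take symmetric parts and use \eqref{D-increment}. The last $J+1$ indices contribute $o(1)$, so
\[
\big\||\omega|^2\big\|\lesssim1+\big(\rho_0^{-1/6}+\rho_0^2/J\big)\|b\|+o(1).
\]
It remains to choose $\rho_0$, then $J$, and then $\e$.
\end{proof}

\subsection{Global existence}\label{closing}

We apply Proposition \ref{compact} with $\delta$ small enough for its first term to be absorbed in \eqref{reduction}. This gives $\|b\|+\cH\lesssim1+\||\omega|^2\|$. Proposition \ref{spin} then gives $\|b\|+\cH\lesssim1$. Together with Proposition \ref{orbital}, this proves Theorem \ref{apriori}.

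For $T=1$, we have $V=Q$, and \eqref{H1} and \eqref{H2} follow from the local theory. Their left-hand sides depend continuously on $T$, apart from jumps of size $o(1)$ at the integers. As long as they hold, Theorem \ref{apriori} improves both of them. Moreover, Lemma \ref{lem-V}, \eqref{shell}, and \eqref{small} give $\|\p U\|_{H^{100}}\lesssim1$ and $|U_t|=o(1)$, so the solution can be continued. Thus it exists for all $t\ge0$, and time reversal completes the proof of Theorem \ref{main-th}(i).

\subsection{Scattering}

We may now take $T=\infty$. Then $b\in\ell^2$ and $(\omega_n)\in\ell^4$. For $n\le t<n+1$, let $\hat Q=S_{n,(\xi_n,v_n,R_n,0)}$, which is an exact moving skyrmion. Since $b_n\to0$ and $\omega_n\to0$, we have
\begin{equation}\label{uniform}
\|\p^{\le1}(U-\hat Q)(t)\|_{L^\infty}+\|\p^{\le1}(W-\hat Q)(t)\|_{L^\infty}\to0.
\end{equation}
Indeed, this is clear for bounded $\rho$, and all terms are $O(\rho^{-4/5})$. For large $\rho$, $|\p U^0|\lesssim\rho^{-4/5}|\p\vec U|$, and therefore $\|\p(U^0-\hat Q^0)(t)\|_{L^2}\to0$.

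We say that a function \textit{scatters} if it is asymptotic to a free wave in $\dot H^1\times L^2$. By completeness, a function scatters if, for every $\delta>0$, it is eventually within $\delta$ of a function that scatters. We apply this remark to the terms of
\[
\vec U-\vec{\hat Q}=\vec\phi+(\vec V-\vec W)+(\vec W-\vec{\hat Q}).
\]
With $\vartheta=\chi(t-t_0)$, the function $\vec\phi-G(\vartheta F)$ is a free wave for $t\ge t_0+1$. By \eqref{rad-energy} and \eqref{shell}, the energy of $G(\vartheta F)$ is uniformly small when $t_0$ is large. So $\vec\phi$ scatters. The second term tends to zero in the energy norm, by \eqref{V-W}.

For the third term, fix $m$ and write $W=W_1+W_2$, where, with $\chi_0:=1$,
\[
W_1=\sum_{n=0}^{m-1}(\chi_n-\chi_{n+1})S_n,\qquad W_2=\chi_mS_m+\sum_{n>m}\chi_n(S_n-S_{n-1}).
\]
By \eqref{cone} and \eqref{tail}, $\|\Box\vec W_1(t)\|_{L^2}=O_m(t^{-2})$, so $\vec W_1$ scatters. The function $W_2$ vanishes for $\nu\le m-2$ and equals $W$ for $\nu\ge m+3$, where $|\p W|\lesssim\rho^{-3}+a_\nu\rho^{-1}$. In between, $|\p\vec W_2|\lesssim\rho^{-2}+(|\omega_m|+a_\nu)\rho^{-1}$. Using \eqref{shell} and \eqref{uniform}, we get
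\[
\limsup_{t\to\infty}\|\p(\vec W_2-\vec{\hat Q})(t)\|_{L^2}\lesssim|\omega_m|+\|a\|_{\ell^2(n\ge m-1)},
\]
which tends to zero as $m\to\infty$. Hence there is a free wave $\pi_+$ with
\begin{equation}\label{scatter}
\|\p(U-\hat Q)(t)-(0,\p\pi_+(t))\|_{L^2}\to0.
\end{equation}

The momentum density is a polynomial in $\p U$ with terms of degrees two and four. By \eqref{uniform} and \eqref{scatter}, the conserved momentum of $U$ is asymptotically the sum of that of $\hat Q$ and the conserved momentum of $\pi_+$. By Lorentz covariance, the momentum of $\hat Q$ is $E[Q]\,v_n/\sqrt{1-|v_n|^2}$. Thus $v_n$ has a limit $v_+$.

Finally, $\xi_{n+1}-\xi_n\to v_+$ and $|R_{n+1}-R_n|\lesssim|\omega_n|+a_n$. Let $\xi_+$ be a mollification of the piecewise linear curve through the points $(n,\xi_n)$. On $[n,n+1]$, let $R_+$ follow the geodesic from $R_n$ to $R_{n+1}$, parametrized by $\chi(t-n)$. These curves have the properties stated in Theorem \ref{main-th}(ii). Moreover, $\cQ-\hat Q\to0$ uniformly and, because $\vec Q\in L^2$, $\p(\cQ-\hat Q)\to0$ in $L^2$. In view of \eqref{uniform} and \eqref{scatter}, the proof of Theorem \ref{main-th} is complete.

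\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Propositions \ref{coercive} and \ref{nontrap}. The notation introduced below is independent of the one in the main argument. A dot stands for $r\,d/dr$, and
\[
a=-f',\qquad b=\frac{\sin f}r,\qquad c=\cos f,\qquad p=\frac ab,\qquad y=b^2,\qquad n=1+pc,
\]
\[
\Sigma=a^2(1+2y)-2y-y^2.
\]
Thus $a,b,b$ are the singular values of $\nabla Q$. From \eqref{ode}, we compute
\begin{equation}\label{system}
\begin{gathered}
\dot c=p(1-c^2),\qquad\dot y=-2ny,\qquad(1+2y)\dot a=-2a+2bc(a^2-1-y),\\
(1+2y)\dot p=p(2y-1)+c\,[p^2(1+4y)-2-2y],\qquad\dot\Sigma=-4(a^2-y)(1+y).
\end{gathered}
\end{equation}
Also, $(p,y)\to(1,\beta^2)$ as $r\to0$, and $(p,y)\to(2,0)$ as $r\to\infty$.

\begin{lemmaA}
For all $r>0$, we have $p\ge\max\{1,2-2y\}$ and $0<\Sigma<\frac{14}5y(1+y)$.
\end{lemmaA}

\begin{proof}
Suppose that $(r_1,r_2)$ is a maximal interval on which $p<1$. Then $r_2<\infty$, and $y$ decreases strictly on this interval, since $n>0$ there. Where $p=1$, we have $(1+2y)\dot p=(2y-1)(1+c)$. Hence $y(r_2)\ge1/2$ and $y(r_1)>1/2$. If $r_1>0$, this gives $\dot p(r_1)>0$, a contradiction. If $r_1=0$, it contradicts the expansion
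\[
p=1+\frac{\beta^2(2\beta^2-1)}{10(1+2\beta^2)}\,r^2+O(r^4),
\]
which follows from \eqref{system}. So $p\ge1$. Then $\Sigma$ decreases to $0$, strictly for large $r$, and thus $\Sigma>0$.

If $p+2y$ takes a value below $2$, consider the largest radius at which it takes this value. There, $\dot p+2\dot y\ge0$ and $y<1/2$. By \eqref{system}, $(1+2y)(\dot p+2\dot y)$ is an affine function of $c$. Its values at $c=1$ and $c=-1$ are
\[
(1+p)[p-2+2y(2p-1)-4y(1+2y)]<0,\qquad(p-1)[8y^2+2y-4py-p-2]\le0.
\]
As $|c|<1$, this is a contradiction.

For the last inequality, put
\[
q=\frac\Sigma{y(1+y)},\qquad\sigma=\frac{1+y}{1+2y}\in\Big(\frac12,1\Big),\qquad P=p^2=(q+3)\sigma-1.
\]
Then
\[
\dot q=\frac{2q}\sigma(n-n_*),\qquad n_*:=\frac{2\sigma(P-1)}q,\qquad\dot\sigma=2n(1-\sigma)(2\sigma-1).
\]
We have $q(0)<1$ and $q(\infty)=2$. Suppose that $q$ has an interior maximum with $q\ge14/5$. At that point, $P\ge19/10$, $n=n_*>0$, $\dot n\le\dot n_*$, and $0<\dot\sigma\le n/4$. Since $\dot q=0$,
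\[
\dot n=P-(n-1)^2+\frac{(n-1)(P+1)}{2\sigma P}\,\dot\sigma,\qquad\dot n_*=\frac{4P}q\,\dot\sigma.
\]
Therefore,
\begin{equation}\label{max}
1\le\frac{(n-1)^2}P+\frac{4\dot\sigma}q+\frac{(1-n)(P+1)}{2\sigma P^2}\,\dot\sigma.
\end{equation}
We show that the right-hand side is less than $1$.

If $n\le1$, it is at most $\frac{10}{19}+\frac5{14}+\frac1{16}<1$.

If $n\ge1$, the last term can be dropped, and $P=1+\frac{nq}{2\sigma}\ge1+\frac75n$. For $1\le n\le2$, we obtain the bound $\frac5{19}+\frac57<1$.

If $n\ge2$, the relation $n=2\sigma^2+2\sigma(3\sigma-2)/q$ forces $\sigma>4/5$ and
\[
n\le\frac{29\sigma^2-10\sigma}7\le\frac{19}7-6(1-\sigma).
\]
The right-hand side of \eqref{max} is then at most $\frac5{19}(n-1)^2+\frac{10}{21}n(\frac{19}7-n)$. This expression decreases for $n\ge2$, and at $n=2$ it equals $\frac5{19}+\frac{100}{147}<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coercive}]
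\textit{Step 1: a formula for $H$.} Smooth tangent fields with compact support in $\R^3\setminus\{0\}$ are dense, and each of them equals $-V\cdot\nabla Q$ for a vector field $V$. As $Q$ is critical, $H$ is the second derivative of the energy along $Q\circ(\mathrm{id}+sV)^{-1}$. Work in an orthonormal frame whose first vector is radial. Let $B_{ij}=\p_jV_i$ be the components of $\nabla V$, and let $F=I+sB$. After a change of variables, the energy is
\[
\frac12\int\Big\{|\mathrm{diag}(a,b,b)F^{-1}|^2\det F+\frac{|F\,\mathrm{diag}(b^2,ab,ab)|^2}{\det F}\Big\}dx.
\]
Let $B'$ be the tangential $2\times2$ block of $B$, and set
\[
e=a^2+y^2+2a^2y,\qquad d=4y-a^2+4a^2y+y^2.
\]
Expanding to second order in $s$, we find that $H$ is the integral of
\begin{equation}\label{density}
\begin{aligned}
&a^2(1+2y)B_{11}^2-(a^2+y^2)B_{11}\tr B'+y(1+a^2+y)(\tr B')^2\\
&\quad+y(1+a^2)(B_{23}-B_{32})^2-d\det B'\\
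&\quad+\sum_{j=2,3}\big[a^2(1+y)B_{1j}^2+y(1+y)B_{j1}^2+eB_{1j}B_{j1}\big].
\end{aligned}
\end{equation}
By $O(3)$ invariance, $H$ is diagonalized by vector spherical harmonics. Let $\mathsf Y$ be a real normalized spherical harmonic of degree $\ell$, let $k=\ell(\ell+1)$, and let $\nabla_\theta$ be the gradient on the unit sphere. We use the identity $\int\det(\nabla_\theta\mathsf w)=\frac12\int|\mathsf w|^2$, valid for vector fields $\mathsf w$ on $\mathbb S^2$.

\textit{Step 2: the fields $V=w(r)\,\theta\times\nabla_\theta\mathsf Y$, $\ell\ge1$.} Here \eqref{density} gives
\[
H=k\int\Big\{y(1+y)\dot w^2-ew\dot w+\Big[ky(1+a^2)+a^2(1+y)-\frac d2\Big]w^2\Big\}dr.
\]
Adding $\frac12(r\Sigma w^2)'$ inside the braces and using \eqref{system}, we get
\[
H=k\int\big\{y(1+y)(\dot w-w)^2+(k-2)y(1+a^2)w^2\big\}dr.
\]
The integrand vanishes identically only if $w=0$, or if $\ell=1$ and $w$ is a multiple of $r$. The latter case corresponds to the rotations.

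\textit{Step 3: the fields $V=u(r)\mathsf Y\theta+w(r)\nabla_\theta\mathsf Y$, $\ell\ge1$.} Set $z=u-w$, $\tau=2u-kw$, and $\Delta=u^2-kuw+kw^2/2$. Then
\[
\dot\Delta=\dot u\tau-kz\dot w,\qquad\tau^2=4\Delta+k(k-2)w^2,\qquad kz^2=2\Delta+(k-2)u^2.
\]
By \eqref{density}, $H$ is the integral in $dr$ of
\[
a^2(1+2y)\dot u^2-(a^2+y^2)\dot u\tau+y(1+a^2+y)\tau^2-d\Delta+k\big[a^2(1+y)z^2+y(1+y)\dot w^2+ez\dot w\big].
\]
Adding $(r\Sigma\Delta)'$, we obtain $H=\int\mathcal I\,dr$, where
\begin{equation}\label{I}
\begin{aligned}
\mathcal I={}&a^2(1+2y)\dot u^2-2y(1+y-a^2)\dot u\tau+y^2\tau^2+ky(1+y)(\dot w+z)^2\\
&+(k-2)\big[ky(1+a^2)w^2+(a^2-y)(1+y)u^2\big].
\end{aligned}
\end{equation}

\textit{The case $\ell\ge2$.} The first three terms of \eqref{I} are bounded from below by $-y\mu\tau^2$, where
\[
\mu=\frac{(1+y-a^2)^2}{p^2(1+2y)}-y.
\]
If $a^2\ge1+y$, the upper bound for $\Sigma$ gives $a^2-1-y<1+2y$, and so $\mu<0$. If $a^2<1+y$, then $p\ge1$ and $\Sigma>0$ give
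\[
\mu\le\frac1{p^2(1+2y)}-y\le\frac12-y,\qquad(p^2-1)(1+2y)>1-y.
\]
Hence we only need to consider $y<1/2$ and $\mu>0$. Since $k\ge6$, the Cauchy-Schwarz inequality bounds $y\mu\tau^2$ by the second line of \eqref{I} times
\[
\gamma=\mu\Big[\frac1{(p^2-1)(1+y)}+\frac3{2(1+a^2)}\Big].
\]
If $1/5\le y<1/2$, then $\gamma\le\frac23(1-4y^2)+\frac54(\frac12-y)<1$. If $y\le1/5$, then $p\ge8/5$, and $\gamma\le\frac{25}{64}(\frac{25}{39}+\frac32)<1$. Thus $\mathcal I\ge0$, and $\mathcal I\equiv0$ forces $w=0$ and $\dot w+z=0$, i.e., $V=0$.

\textit{The case $\ell=1$.} Now $\tau=2z$ and $\Delta=z^2$. With $j=\dot w+z$,
\[
\begin{aligned}
\mathcal I-\tfrac12(r\Sigma z^2)'={}&a^2(1+2y)\dot u^2-[\Sigma+4y(1+y-a^2)]\dot uz+2y(1+y)j^2+\Sigma jz\\
&+\big[4y^2-\tfrac32\Sigma+2(a^2-y)(1+y)\big]z^2.
\end{aligned}
\]
This form in $(\dot u,j,z)$ is positive definite provided that
\[
K:=4y^2-\frac32\Sigma+2(a^2-y)(1+y)-\frac{[\Sigma+4y(1+y-a^2)]^2}{4a^2(1+2y)}-\frac{\Sigma^2}{8y(1+y)}>0.
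\]
For fixed $y$, $\Sigma$ is affine in $a^2$, and so $K$ is concave in $a^2$. By Lemma A.1, it is enough to check $\Sigma=0$ and $\Sigma=\frac{14}5y(1+y)$. The corresponding values of $K$ are
\[
\frac{2y^2(5+12y+15y^2+4y^3)}{(1+2y)^2(2+y)},\qquad\frac{y(14+6679y+6217y^2+3748y^3+2196y^4)}{50(1+2y)^2(24+19y)},
\]
both of which are positive. The form therefore vanishes identically only if $u=w$ is constant, which corresponds to the translations.

\textit{Step 4: conclusion.} For $\ell=0$, the perturbation is a variation $\delta f$ of the profile. In the variable $(r^2+2\sin^2f)^{1/2}\delta f$, $H$ is a positive multiple of the quadratic form of an operator $-\p_r^2+2r^{-2}+O(\jb r^{-6})$ on $L^2(0,\infty)$. By \cite[Theorem 1.1]{CDSS}, this operator has no eigenvalues, so it is nonnegative. Its zero energy solutions behave like $r^2$ or $r^{-1}$ at infinity. Hence a null vector of $H$ in $\dot H^1$ would be an eigenfunction, and there is none.

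By density and Fatou's lemma, $H\ge0$ on tangent fields in $\dot H^1$, and its null space is $\cZ$. Finally,
\[
\begin{aligned}
H(w)={}&\int\Big\{|\nabla w|^2+\sum_{i<j}|\p_iw\wedge\p_jQ+\p_iQ\wedge\p_jw|^2\Big\}\\
&+\int\Big\{2\sum_{i<j}(\p_iQ\wedge\p_jQ)\cdot(\p_iw\wedge\p_jw)-\Lambda|w|^2\Big\}.
\end{aligned}
\]
After an integration by parts, the second integral is weakly continuous on $\dot H^1$. If $\|w_j\|_{\dot H^1}=1$, $H(w_j)\to0$, and $\Pi w_j\to0$, then every weak limit lies in $\cZ\cap\ker\Pi=\{0\}$. This gives $\liminf H(w_j)\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nontrap}]
For $\psi\in\R^4$, Lagrange's identity gives
\[
\bP\psi\cdot\psi=(|\eta|^2-\zeta_0^2)\,M\psi\cdot\psi-|\psi\wedge(\eta\cdot\nabla Q)|^2.
\]
Let $\eta_r$ be the radial component of $\eta$ and $\eta_\theta$ the length of its tangential part. In a suitable orthonormal basis of $\R^4$ starting with $Q$, we have $\eta\cdot\nabla Q=(0,a\eta_r,b\eta_\theta,0)$ and
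\[
M=\mathrm{diag}(1+a^2+2y,\ 1+2y,\ 1+a^2+y,\ 1+a^2+y).
\]
It follows that the eigenvalues of $M^{-1/2}\bP M^{-1/2}$ are $\al_j(r)\eta_r^2+\gamma_j(r)\eta_\theta^2-\zeta_0^2$, $0\le j\le3$, where $\al_0=\gamma_0=1$ and
\[
\begin{gathered}
\al_1=\al_2=\frac{1+y}{1+a^2+y},\qquad\al_3=\frac{1+2y}{1+a^2+2y},\\
\gamma_1=\frac{1+y}{1+2y},\qquad\gamma_2=\frac{1+a^2}{1+a^2+y},\qquad\gamma_3=\frac{1+a^2+y}{1+a^2+2y}.
\end{gathered}
\]
We claim that
\begin{equation}\label{herglotz}
\dot\gamma_j<2\gamma_j,\qquad0\le j\le3.
\end{equation}

By Lemma A.1, $p^2<24/5$, so $|n|<4$. As $\gamma_1=\sigma$, we get $\dot\gamma_1/\gamma_1\le|n|/2<2$. Next, $\dot\gamma_3/\gamma_3=\frac{1+a^2}{1+a^2+2y}\,\dot\gamma_2/\gamma_2$, so only $j=2$ remains. By \eqref{system}, this case is equivalent to
\[
abc\Big[1+\frac{2y}{1+2y}\cdot\frac{a^2-1-y}{1+a^2}\Big]-\frac{2y}{1+2y}\cdot\frac{a^2}{1+a^2}<1+a^2.
\]
The bracket lies in $(0,2-p^{-2}]$, so the inequality holds if $c\le0$. For $c>0$, since $2p-p^{-1}\le3p-2$, it is enough to have
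\[
cy(3p-2)\le1+yp^2.
\]
This is true if $y\le4$, if $c\le8/9$, or if $p\ge2$. Suppose that $y>4$ and $c>8/9$ at some radius. As $y$ decreases where $c\ge0$, we have $y>4$ all the way from the radius where $c=0$. On this interval, \eqref{system} gives $dp/dc\ge\frac79(1-c^2)^{-1}$. Hence $p\ge1+\frac7{18}\log17>2$, and \eqref{herglotz} is proved.

Take $X=w(r)x/r$, with $w=r\jb r^{-1}\exp(-C/\jb r)$. For $x\ne0$,
\[
\mathcal D_X(\al_j\eta_r^2+\gamma_j\eta_\theta^2)=(2w'\al_j-w\al_j')\eta_r^2+\frac wr(2\gamma_j-\dot\gamma_j)\eta_\theta^2.
\]
We have $|\al_j'|/\al_j\lesssim r\jb r^{-3}$ and $w'/w>Cr\jb r^{-3}$. So, for $C$ large, this expression is positive whenever $\eta\ne0$. By first order perturbation theory for symmetric matrices \cite[Chapter II]{K}, the eigenvalues of the form $\mathcal D_X\bP$ on $\ker\bP$, relative to $M$, are the derivatives of those branches that vanish at the given point. This remains true when branches coincide. Hence $\mathcal D_X\bP$ is positive definite on $\ker\bP$ for $x\ne0$ and $\zeta\ne0$. At $x=0$, its restriction to $\ker\bP$ is $2w'(0)\zeta_0^2M$, which is also positive definite. The existence of $c_0$ now follows from homogeneity and compactness.
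\end{proof}

\end{document}
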